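\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ext}{{\wedge}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Extensive chaos in networks driven by a rotation]{Extensive chaos and SRB measures in networks driven by a rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study networks of $N$ simple units, such as North-South maps of the circle, that excite and inhibit one another through Gaussian couplings. The couplings are drawn once and are modulated, as weakly as one likes, by a rigid rotation. The network is thus a $C^\infty$ map of a torus, with no noise and no hyperbolic component. We prove that if the coupling strength exceeds $1$, then with probability exponentially close to one in $N$, \emph{every} invariant measure has a number of positive Lyapunov exponents proportional to $N$, and every limit of the time averages of Lebesgue almost every orbit is an SRB measure. For units without memory we find the limiting Lyapunov spectrum. It is the same for all invariant measures, and it shows that the threshold is sharp. For strong coupling we obtain a physical measure. The main tool is a general theorem by which, in high dimension, finite-time exponents control infinite-time ones.
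\end{abstract}

\maketitle

\section{Introduction}

Lyapunov exponents are easy to estimate on a computer and hard to bound from below. Expansion accumulated over any length of time can be undone later, when expanded vectors turn into contracted directions. Such cancellations produce the sinks of Newhouse \cite{New74} and the vanishing exponents of Bochi \cite{Bochi}. Most proofs that a smooth nonlinear system is chaotic on a set of positive volume therefore rest on some structure that keeps them in check. This may be a family of invariant cones, dynamics close to one-dimensional \cite{Jak,BC,WY}, a strongly hyperbolic subsystem that drives the rest \cite{Viana,BerCar}, a specially constructed perturbation \cite{BerTur}, or noise \cite{BXY}.

Large networks seldom come with such structure. Tanzi and Young \cite{TY} asked how hyperbolicity shows itself in networks, how the number of positive exponents is reflected in their behavior, and whether SRB and physical measures remain meaningful there. They constructed a physical SRB measure for North-South flows interacting with an Anosov environment. That measure has a single positive exponent, the one of the environment. Much more is expected when many units interact directly. Mean-field calculations predict that randomly coupled networks become chaotic above a critical coupling strength \cite{SCS,MSS}. Simulations show a number of positive exponents proportional to the size of the network \cite{EWA}, a phenomenon known as \emph{extensive chaos}, and large-$N$ descriptions of the whole spectrum have appeared recently \cite{Clark,WangDai}. It has also been conjectured that windows of stable behavior disappear as the dimension grows \cite{ASC}. We know of no proof that these predictions govern Lebesgue typical orbits of a finite deterministic network for all time.

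In this paper we prove statements of this kind for a class of networks in which the Anosov environment of \cite{TY} is replaced by a rigid rotation and the units act on one another. Neither the environment nor the units need have any positive exponent in isolation. Above a coupling threshold, a positive fraction of the exponents of the network is positive, for all invariant measures at once. In particular there are no attracting invariant curves and no strange nonchaotic attractors, however small their basins. The statistics of typical orbits are described by SRB measures whose entropy and unstable dimension are proportional to $N$.

High dimension is what makes the proof work. To cancel the expansion in a positive fraction of all directions, about $N^2$ coincidences are needed, while an orbit has only $N$ coordinates with which to arrange them. We turn this count into an estimate for a negative moment of the derivative, integrated over initial conditions. The rotation is used only to prevent early recurrence. This leaves a little unused randomness in the couplings at every time scale, enough to carry the estimate from each scale to the next with summable losses.

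Several ingredients have precedents. Independent parameters at all scales have been extracted from a function sampled along a rotation by Chan \cite{Chan} and Chulaevsky \cite{Chu}, for Schr\"odinger operators; see also \cite{You97} for linear cocycles over rotations. Fractional moments are standard in localization theory \cite{AM}, and the one we use is modeled on Harish-Chandra's spherical functions. Our finite-time estimate combines Newman's calculation for independent matrices \cite{Newman} with Herman's subharmonicity argument \cite{Herman}. As in \cite{CY,TY}, the SRB property is obtained from the entropy formula, and our use of Yomdin's theorem follows Kozlovski \cite{Koz} and Burguet \cite{Bur}.

Two things are not proved here. The modulation can be arbitrarily weak, but we cannot remove it. Also, we obtain a physical measure only when the coupling is strong depending on $N$. For fixed coupling we show that all limits of typical time averages are SRB measures, but not that these averages converge.

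\section{Model description}

Sect.~\ref{S:overview} describes the model in words. The definitions are in Sect.~\ref{S:precise} and the assumptions in Sect.~\ref{S:assume}.

\subsection{Overview}\label{S:overview}
The network has $N$ units, each described by a phase on the circle. In one time step each unit moves under its own map and is then rotated by the sum of the inputs it receives. An input advances or retards its target, according to the connection and to the phase of the sender. The strengths of the connections depend smoothly on the state of an environment, a pacemaker that turns at constant speed and receives no feedback. Randomness enters only when the connections are chosen. From then on the evolution is deterministic.

\subsection{Precise model description}\label{S:precise}
Let $\T=\R/2\pi\Z$. Lebesgue measures on tori are normalized to have mass one, and norms are Euclidean.

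\medskip\noindent
A. {\it The environment.} This is the rotation $\theta\mapsto\theta+\omega$ of $\T$.

\medskip\noindent
B. {\it The units in isolation.} Unit $i$ evolves by a $C^\infty$ map $g_i:\T\to\T$, and we write $G(z)=(g_1(z_1),\dots,g_N(z_N))$. If all $g_i$ are constant, the units are called \emph{memoryless}. The next state of such a unit is determined by its input, as in the neural networks of \cite{MSS}.

\medskip\noindent
C. {\it The couplings.} Fix numbers $a_k>0$ with $\sum_{k\ge0}a_k^2=1$, and consider the random function
\[
\zeta(\theta)=\sum_{k\ge0}a_k(u_k\cos k\theta+v_k\sin k\theta),
\]
where the $u_k,v_k$ are independent standard Gaussians. The entries of the $N\times N$ matrices $A(\theta)$ and $B(\theta)$ are $2N^2$ independent copies of $\zeta$. The symbols $\PP$ and $\E$ refer to the choice of $A$ and $B$.

\medskip\noindent
D. {\it The full model.} Given a coupling strength $\gamma>0$, define $F:\T\times\T^N\to\T\times\T^N$ by
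\begin{equation}\label{E:model}
\begin{gathered}
F(\theta,z)=(\theta+\omega,f_\theta(z)),\\
f_\theta(z)=G(z)+\frac{\gamma}{\sqrt N}\big(A(\theta)\cos z+B(\theta)\sin z\big).
\end{gathered}
\end{equation}
Here $\cos$ and $\sin$ act on each coordinate. We write $F^n(\theta,z)=(\theta+n\omega,f^n_\theta(z))$, and $Df^n_\theta$ is the derivative in $z$. Thus
\begin{equation}\label{E:deriv}
\begin{gathered}
Df_\theta(z)=DG(z)+X(\theta,z),\\
X(\theta,z)=\frac{\gamma}{\sqrt N}\big(B(\theta)\diag(\cos z)-A(\theta)\diag(\sin z)\big).
\end{gathered}
\end{equation}
For fixed $(\theta,z)$, the entries of $X(\theta,z)$ are independent centered Gaussians of variance $\gamma^2/N$.

\subsection{Technical assumptions}\label{S:assume}
The data $\omega$, $(a_k)$ and $R_0$ below do not depend on $N$.
\begin{itemize}
\item[(A1)] There are $c>0$ and $\tau\ge1$ with $\operatorname{dist}(n\omega,2\pi\Z)\ge cn^{-\tau}$ for all $n\ge1$.
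\item[(A2)] The $a_k$ decay faster than any power of $k$, and $a_k\ge c\exp(-k^\beta)$ for some $c>0$ and $0<\beta<1/\tau$.
\item[(A3)] $|g_i'|\le R_0$ for all $i$.
\end{itemize}
We put $b=1-\beta\tau\in(0,1)$. By (A2), $F$ is almost surely $C^\infty$.

\medskip\noindent
{\bf Example.} Let $a_0=\sqrt{1-\varepsilon^2}$, and let $a_k$ be proportional to $\varepsilon e^{-\sqrt k}$ for $k\ge1$. Then (A1) and (A2) hold for almost every $\omega$ and every $\varepsilon\in(0,1)$. For small $\varepsilon$, each coupling is a constant plus a function that is small in the $C^\infty$ topology.

\section{Statement of the main results and an illustrative example}

\subsection{Main results}
Let $s_1(M)\ge\dots\ge s_N(M)$ be the singular values of a matrix $M$, so that $\|\ext^kM\|=s_1(M)\cdots s_k(M)$. The finite-time exponents at $x=(\theta,z)$ are
\[
\lambda_i(n,x)=\frac1n\log s_i(Df^n_\theta(z)).
\]
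For every invariant probability measure $\mu$ they converge $\mu$-a.e.\ to the Lyapunov exponents $\lambda_i(x)\in[-\infty,\infty)$. The remaining exponent of $F$, that of the rotation, is zero. Every such $\mu$ projects to Lebesgue measure in $\theta$. Hence a statement that holds for a.e.\ $\theta$ and \emph{every} $z$ holds almost everywhere for all invariant measures.

Define
\[
\ell(u)=\log\gamma+\tfrac12\log(1-u),\qquad L(\alpha)=\int_0^\alpha\ell(u)\,du\quad(0\le\alpha\le1).
\]
For $\gamma>1$ the maximum of $L$ is attained at $1-\gamma^{-2}$ and equals
\[
h_\gamma=\log\gamma-\tfrac12(1-\gamma^{-2})>0.
\]
The quantities $\omega$, $(a_k)$, $R_0$ and $\gamma$ are chosen first, and constants may depend on them unless we say otherwise.

\begin{theorem}\label{T:lyap}
For every $\delta\in(0,1)$ there are $T\ge1$ and $c_0>0$ such that for large $N$, with probability at least $1-e^{-c_0N}$, the following hold for all $k\le(1-\delta)N$.
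\begin{itemize}
\item[(a)] For a.e.\ $\theta$ and every $z\in\T^N$,
\[
\liminf_{n\to\infty}\frac1N\sum_{i\le k}\lambda_i(n,\theta,z)\ge L(k/N)-\delta .
\]
\item[(b)] If the units are memoryless, the corresponding upper limit is at most $L(k/N)+\delta$ for all $(\theta,z)$.
\item[(c)] For every invariant probability measure $\mu$,
\[
\Big|\int\sum_{i\le k}\lambda_i(x)\,d\mu-\int\sum_{i\le k}\lambda_i(T,x)\,d\mu\Big|\le\delta N .
\]
\end{itemize}
\end{theorem}

Part (c) says that the spectrum of any invariant measure can be read off from orbit segments whose length does not depend on $N$.

\begin{corollary}\label{C:ext}
{\rm(a)} If $\gamma>1$, there is $c>0$ such that for large $N$, with probability at least $1-e^{-cN}$, we have $\liminf_n\lambda_{\lceil cN\rceil}(n,\theta,z)\ge c$ for a.e.\ $\theta$ and every $z$.

{\rm(b)} If the units are memoryless, then for every $\gamma>0$ and $\alpha\in(0,1)$,
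\[
\lambda_{\lceil\alpha N\rceil}\to\ell(\alpha),\qquad \frac1N\#\{i:\lambda_i>0\}\to\max\{0,1-\gamma^{-2}\}
\]
in probability as $N\to\infty$, uniformly over all ergodic invariant measures.
\end{corollary}

We turn to the statistics of typical orbits.

\begin{definition}
An {\bf empirical limit} of $x$ is a weak$^*$ accumulation point of $\frac1n\sum_{t<n}\delta_{F^tx}$. A measure is {\bf physical} if it is the only empirical limit of each point in a set of positive Lebesgue measure. An invariant measure is {\bf SRB} if it has a positive exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds.
\end{definition}

Since $F$ need not be invertible, the last condition is understood in the natural extension, as in \cite{QZ}.

\begin{theorem}\label{T:srb}
For every $N$ and $\gamma$, almost surely, every empirical limit $\mu$ of Lebesgue almost every point satisfies $\log|\det DF|\in L^1(\mu)$ and
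\begin{equation}\label{E:pesin}
h_\mu(F)=\int\sum_i\lambda_i^+\,d\mu .
\end{equation}
If $\gamma>1$ and $\delta>0$, then for large $N$, with probability exponentially close to one, all these measures are SRB, with unstable manifolds of dimension at least $cN$ and with entropy at least $(h_\gamma-\delta)N$.
\end{theorem}

\begin{theorem}\label{T:phys}
For every $N\ge1$ and $\delta>0$ there is $\gamma(N,\delta)$ such that if $\gamma\ge\gamma(N,\delta)$, then with probability at least $1-\delta$ the map $F$ has an ergodic, absolutely continuous, and hence physical, measure with $N$ positive Lyapunov exponents.
\end{theorem}

Theorem \ref{T:lyap} is deduced from a general result that makes no use of the form of $G$. Given $T\ge1$, $K\ge0$ and a nonempty set $I\subset\{1,\dots,N\}$, let
\begin{gather*}
H(\theta,z)=\frac1{N|I|(T+1)}\sum_{k\in I}\log\|\ext^kDf^T_\theta(z)\|,\\
S^K(n,x)=\frac1{N|I|}\sum_{k\in I}\sum_{i\le k}\max\{\lambda_i(n,x),-K\}.
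\end{gather*}
Define $S^K(x)$ in the same way, with $\lambda_i(x)$ in place of $\lambda_i(n,x)$.

\begin{theorem}\label{T:crit}
Let $G$ in \eqref{E:model} be an arbitrary $C^\infty$ map of $\T^N$, and fix $T$ and $I$. The following holds with probability at least $1-2e^{-N|I|/2}$. Suppose that $H$ is finite everywhere, let $R\ge0$ satisfy $\sup\|Df\|\le e^R$, and let $K\ge0$. Then
\[
\liminf_{n\to\infty}S^K(n,\theta,z)\ge\min H-\Delta,\qquad \int S^K d\mu\ge\int H\,d\mu-\Delta
\]
for a.e.\ $\theta$, every $z$, and every invariant probability measure $\mu$. Here
\[
\Delta=C\,T^{-b}+\frac{4(2R+K+1)}{|I|},
\]
and $C$ depends only on $\omega$, $(a_k)$ and $\min\{\gamma,1\}$.
\end{theorem}

The first term of $\Delta$ is the sum of the losses over all time scales. The second is the price of treating every orbit, and it is small when many exterior powers are available.

\subsection{An illustrative example}
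Take $g_i(z)=z-\frac12\sin z$, a North-South map, and take the couplings from the example in Sect.~\ref{S:assume}. Without coupling, almost every orbit converges to the invariant circle $\{z=0\}$ and the topological entropy is zero. With $\gamma=2$ and $N$ large, typical time averages accumulate only on SRB measures, whose entropy per unit is at least $\log2-\frac38-o(1)\approx0.318$. For memoryless units and $\gamma=2$, three quarters of the exponents of every ergodic measure are positive, up to $o(N)$.

Expansion of volume is not the reason for these conclusions. For memoryless units and $1<\gamma<\sqrt e$ we have $L(1)=\log\gamma-\frac12<0$. By Theorem \ref{T:lyap}(b), the sum of the exponents of every invariant measure is then negative.

\section{Gluing orbit segments: a preliminary estimate}\label{S:glue}

In this section $G$ is an arbitrary $C^\infty$ map of $\T^N$.

\subsection{Setup and main proposition}
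Fix $T\ge1$ and let $p=T+1$. We divide time into blocks of $T$ steps, starting at $0,p,2p,\dots$, with one spare step between consecutive blocks. A \emph{block weight} is a measurable function $w(\theta,z)$, positive almost everywhere, that depends on the couplings only through $A(\theta+t\omega)$ and $B(\theta+t\omega)$ for $0\le t<T$. For a set $I\subset\{1,\dots,N\}$, possibly empty, let
\[
\Xi(M)=\prod_{k\in I}\|\ext^kM\|^{-1/4}.
\]
The quantities of interest are
\begin{gather*}
W_m(\theta,z)=\Xi\big(Df^{mp-1}_\theta(z)\big)\prod_{i<m}w(F^{ip}(\theta,z)),\\
Z_m(\theta)=\int_{\T^N}W_m(\theta,z)\,dz .
\end{gather*}
By \eqref{E:deriv} and Fubini's theorem, almost surely $\det DF\ne0$ almost everywhere. So preimages of null sets are null, and $W_m$ is defined almost everywhere.

\begin{proposition}\label{P:main}
Suppose that $\log Z_1\in L^1(\T)$ almost surely. There is a random variable $Y\ge0$ with $\PP(Y>y)\le2e^{-y/2}$ such that almost surely, for a.e.\ $\theta$,
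\begin{equation}\label{E:main}
\limsup_{m\to\infty}\frac1m\log Z_m(\theta)\le\int\log Z_1\,d\theta+C_\#N(|I|+1)\,p^{1-b}+Y .
\end{equation}
The constant $C_\#$ depends only on $\omega$, $(a_k)$ and $\min\{\gamma,1\}$.
\end{proposition}

In Sect.~\ref{S:onestep} we show that $Z_m$ is nearly submultiplicative after averaging over one spare step. The proposition is proved in Sect.~\ref{S:proofmain}.

\subsection{The randomness left in one step}\label{S:onestep}

\begin{lemma}\label{L:step}
Fix $\theta$ and $0\le t<n$, and condition on $A(\theta+s\omega)$ and $B(\theta+s\omega)$ for all $0\le s<n$ with $s\ne t$. There is a deterministic $\sigma\ge\gamma\exp(-Cn^{1-b})$, with $C$ depending only on $\omega$ and $(a_k)$, such that for every $y\in\T^N$:
\begin{itemize}
\item[(i)] $f_{\theta+t\omega}(y)$ and $Df_{\theta+t\omega}(y)$ are conditionally independent;
\item[(ii)] the first has a density bounded by $(1+3/\sigma)^N$;
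\item[(iii)] the second has independent Gaussian entries of variance $\sigma^2/N$.
\end{itemize}
\end{lemma}

\begin{proof}
The points $\theta_s=\theta+s\omega$, $0\le s<n$, are $\rho$-separated with $\rho=\min\{1,c\}n^{-\tau}$. Let $Q=\lceil9/\rho\rceil$ and $a_*=\min_{k<Q}a_k$. The Fej\'er kernel $\mathcal F(x)=\sum_{|k|<Q}(1-|k|/Q)e^{ikx}$ satisfies $\mathcal F(0)=Q$, and $0\le \mathcal F(x)\le\pi^2/(Qx^2)$ for $|x|\le\pi$. Hence for each $s$,
\[
\sum_{s'\ne s}\mathcal F(\theta_s-\theta_{s'})\le\frac{\pi^4}{3Q\rho^2}\le\frac Q2 .
\]
For real numbers $c_s$ with $c_t=1$ it follows that
\begin{align*}
\operatorname{Var}\sum_sc_s\zeta(\theta_s)&=\sum_{k\ge0}a_k^2\Big|\sum_sc_se^{ik\theta_s}\Big|^2\\
&\ge\frac{a_*^2}2\sum_{s,s'}c_sc_{s'}\mathcal F(\theta_s-\theta_{s'})\ge\frac{a_*^2Q}4\sum_sc_s^2\ge a_*^2 .
\end{align*}
So the conditional standard deviation $v$ of $\zeta(\theta_t)$, given the other values, is at least $a_*$. By (A2), $a_*\ge\exp(-Cn^{1-b})$. Put $\sigma=\gamma v$.

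Conditionally, $A(\theta_t)$ and $B(\theta_t)$ are fixed matrices plus $vA'$ and $vB'$, where $A',B'$ have independent standard Gaussian entries. The variables
\[
A'_{ij}\cos y_j+B'_{ij}\sin y_j,\qquad B'_{ij}\cos y_j-A'_{ij}\sin y_j
\]
are again independent standard Gaussians. The value of $f_{\theta_t}$ at $y$ involves only the first family, and its derivative only the second. This gives (i) and (iii). The coordinates of the value are independent Gaussians of variance $\sigma^2$, reduced modulo $2\pi$. Each has density at most $1+\sqrt{2\pi}/\sigma$, which gives (ii).
\end{proof}

The next lemma is where the count of $N^2$ coincidences enters. A negative moment of fixed order can be taken in all exterior powers at the same time.

\begin{lemma}\label{L:minor}
Let $M$ be an $N\times N$ matrix with independent Gaussian entries of variance $\sigma^2/N$ and arbitrary means. For all invertible matrices $P$ and $Q$,
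\[
\E\,\Xi(PMQ)\le\big(C(1+1/\sigma)\big)^{N|I|}\,\Xi(P)\,\Xi(Q),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The hypothesis on $M$ is preserved under multiplication by orthogonal matrices. We may therefore assume that $P$ and $Q$ are diagonal, with decreasing positive entries. If $m_k$ is the leading $k\times k$ minor of $M$, then
\[
\|\ext^k(PMQ)\|\ge\|\ext^kP\|\,|m_k|\,\|\ext^kQ\| .
\]
It remains to bound $\E\prod_{k\in I}|m_k|^{-1/4}$.

For $j\le k$, let $E_{k,j}$ be the space of vectors in $\R^k\times\{0\}\subset\R^N$ orthogonal to the first $j-1$ columns of $M$. Let $d_{k,j}$ be the length of the projection of the $j$th column to $E_{k,j}$. By Gram--Schmidt, $|m_k|=\prod_{j\le k}d_{k,j}$.

Fix $j$ and condition on the first $j-1$ columns. The spaces $E_{k,j}$ increase with $k$ and almost surely have dimension $q=k-j+1$. In an orthonormal basis adapted to them, $d_{k,j}^2=y_1^2+\dots+y_q^2$, where the $y_i$ are independent Gaussians of variance $\sigma^2/N$. Keep only the $r=\lceil q/2\rceil$ terms with $i>q/2$. The inequality of arithmetic and geometric means gives
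\[
d_{k,j}^{-1/4}\le r^{-1/8}\prod_{q/2<i\le q}|y_i|^{-1/(4r)} .
\]
Now multiply over $k\in I$, $k\ge j$. The variable $y_i$ occurs only when $i\le q<2i$. This happens at most $i$ times, each time with $r\ge i/2$. So $y_i$ appears with a total exponent $-e_i$, where $0\le e_i\le\frac12$. Whatever the mean of $y_i$, we have $\E|y_i|^{-e_i}\le(C\sqrt N/\sigma)^{e_i}$. Since each $k$ contributes $\frac14$ to $\sum_ie_i$, the conditional expectation of $\prod_kd_{k,j}^{-1/4}$ is at most
\[
\prod_{k\in I,\ k\ge j}\Big(\frac{C\sqrt N}{\sigma\sqrt{k-j+1}}\Big)^{1/4}.
\]
This bound is deterministic. Integrating out the columns from last to first, we obtain
\[
\E\prod_{k\in I}|m_k|^{-1/4}\le\prod_{k\in I}\Big(\frac{C^k}{\sigma^k}\sqrt{\frac{N^k}{k!}}\Big)^{1/4}.
\]
Since $N^k/k!\le e^N$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:glue}
Fix $\theta$ and $m,m'\ge1$, and let $n=(m+m')p$. Let $\E'$ denote expectation conditioned on the couplings at $\theta+s\omega$ for $0\le s<n$, $s\ne mp-1$. Then
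\[
\E'Z_{m+m'}(\theta)\le e^{\kappa(n)}Z_m(\theta)\,Z_{m'}(\theta+mp\omega),
\]
where $\kappa(n)=CN(|I|+1)n^{1-b}$, and $C$ depends only on $\omega$, $(a_k)$ and $\min\{\gamma,1\}$.
\end{lemma}

\begin{proof}
The conditioning determines the functions $W_m(\theta,\cdot)$ and $W_{m'}(\theta',\cdot)$, where $\theta'=\theta+mp\omega$. For a given $z$ it also determines $y=f_\theta^{mp-1}(z)$ and $Q=Df_\theta^{mp-1}(z)$. Let $y'$ and $M$ be the value and the derivative of $f_{\theta'-\omega}$ at $y$, and let $P(y')=Df^{m'p-1}_{\theta'}(y')$. Then
\[
W_{m+m'}(\theta,z)=W_m(\theta,z)\,W_{m'}(\theta',y')\,\frac{\Xi(P(y')MQ)}{\Xi(P(y'))\,\Xi(Q)} .
\]
By Lemma \ref{L:step}, $M$ and $y'$ are conditionally independent. Average over $M$ using Lemma \ref{L:minor}, then over $y'$ using the bound on its density, and finally integrate in $z$.
\end{proof}

\subsection{Proof of the main proposition}\label{S:proofmain}

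\begin{proof}[Proof of Proposition \ref{P:main}]
By Lemma \ref{L:glue} and induction, $0<Z_m(\theta)<\infty$ for a.e.\ $\theta$, almost surely. Define
\[
U_{m,m'}(\theta)=\Big(\log\frac{Z_{m+m'}(\theta)}{Z_m(\theta)Z_{m'}(\theta+mp\omega)}-\kappa((m+m')p)\Big)^+ .
\]
By Lemma \ref{L:glue} and Markov's inequality, $\PP(U_{m,m'}(\theta)>y)\le e^{-y}$ for a.e.\ $\theta$. In particular $\E U_{m,m'}^2\le2$ and $\E e^{U_{m,m'}/2}\le2$.

For $j\ge1$ write $U_j=U_{2^{j-1},2^{j-1}}$. If $m$ is not a power of $2$, let $2^v$ be the largest power of $2$ dividing $m$, and write $U'_m=U_{m-2^v,2^v}$. For powers of $2$ set $U'_m=0$. Split $m$ according to its binary expansion, and then halve each piece repeatedly. This gives
\begin{align*}
\log Z_m(\theta)\le{}&\sum_{i<m}\log Z_1(\theta+ip\omega)\\
&+\sum_{j\ge1}\ \sum_{0\le i<\lfloor m/2^j\rfloor}\big(\kappa(2^jp)+U_j(\theta+i2^jp\omega)\big)\\
&+(\log_2m)\Big(\kappa(mp)+\max_{m'\le m}U'_{m'}(\theta)\Big).
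\end{align*}
Divide by $m$. By Birkhoff's theorem the first line tends to $\int\log Z_1\,d\theta$. By Borel--Cantelli, $U'_m(\theta)=O(\log m)$ for almost every choice of couplings and of $\theta$, so the third line tends to zero. In the second line, the terms $\kappa(2^jp)$ contribute at most
\[
\sum_{j\ge1}2^{-j}\kappa(2^jp)\le C_\#N(|I|+1)p^{1-b}.
\]

For fixed $j$, the contribution of $U_j$ tends to $2^{-j}\int U_j\,d\theta$, because the rotation by $2^jp\omega$ is ergodic. For every $m$ this contribution is at most $2^{-j}U_j^*(\theta)$, where $U_j^*$ is the ergodic maximal function of $U_j$ for that rotation. The maximal inequality gives $\E\int(U_j^*)^2d\theta\le8$, so $\sum_j2^{-j}U_j^*$ is finite almost everywhere. By dominated convergence, \eqref{E:main} holds with
\[
Y=\sum_{j\ge1}2^{-j}\int U_j\,d\theta .
\]
Since $\sum_{j\ge1}2^{-j}=1$, Jensen's inequality gives $\E e^{Y/2}\le2$.
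\end{proof}

\section{Lyapunov exponents of the network}

\subsection{From an integral to every orbit}
An orbit with poor expansion has a small neighborhood of such orbits. In the exponent, the volume of this neighborhood is of order $N$, while its effect on $Z_m$ is of order $N|I|$.

\begin{proof}[Proof of Theorem \ref{T:crit}]
Apply Proposition \ref{P:main} with $w=1/\Xi(Df^T)$. Then $Z_1=1$ and $\log w=\frac14N|I|\,pH$. With probability at least $1-2e^{-N|I|/2}$ we have $Y\le N|I|$. Writing $n=mp-1$, we then have, for a.e.\ $\theta$,
\begin{equation}\label{E:upper}
\limsup_{m\to\infty}\frac1n\log Z_m(\theta)\le(2C_\#+1)N|I|\,T^{-b}.
\end{equation}

Fix such a $\theta$ and any $z$, and let $|z'-z|\le r_n:=e^{-(2R+K+1)n}$. For $t\le n$ we have $|f^t_\theta(z')-f^t_\theta(z)|\le e^{Rt}r_n\le e^{-n}$. Replacing the factors in the chain rule one at a time, we get
\[
\|Df^n_\theta(z')-Df^n_\theta(z)\|\le C_F\,ne^{2Rn}r_n\le e^{-Kn}
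\]
for large $n$, where $C_F$ is a Lipschitz constant for $Df$. Consequently
\[
s_i(Df^n_\theta(z'))\le2\max\{s_i(Df^n_\theta(z)),e^{-Kn}\}\qquad\text{for all }i .
\]
Since $H$ is finite, it is uniformly continuous. Integrating $W_m(\theta,\cdot)$ over the ball of radius $r_n$ around $z$ therefore gives
\begin{align*}
\frac1n\log Z_m(\theta)\ge{}&\frac{N|I|}4\Big(\frac1m\sum_{i<m}H(F^{ip}(\theta,z))-S^K(n,\theta,z)\Big)\\
&-N(2R+K+1)-o(1)
\end{align*}
as $m\to\infty$. Comparing with \eqref{E:upper}, we find
\begin{equation}\label{E:orbit}
\liminf_{m\to\infty}\Big(S^K(mp-1,\theta,z)-\frac1m\sum_{i<m}H(F^{ip}(\theta,z))\Big)\ge-\Delta ,
\end{equation}
with $C=4(2C_\#+1)$. For a general $n$, let $n'\ge n$ be the next time of the form $mp-1$. Then $s_i(Df^{n'})\le e^{Rp}s_i(Df^n)$, so $S^K(n,x)\ge S^K(n',x)-O(1/n)$. This proves the first assertion. The second follows by integrating \eqref{E:orbit} against $\mu$, since all terms are bounded.
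\end{proof}

\subsection{Expansion over a fixed time}
We return to the maps $G$ of Paragraph B in Sect.~\ref{S:precise}, so that $DG$ is diagonal.

\begin{proposition}\label{P:finite}
There is $R\ge1$ with the following property. Given $T\ge1$ and $\alpha\in(0,1)$, there are $\eta,c>0$ such that for large $N$, with probability at least $1-e^{-cN}$, for all $(\theta,z)$ and all $k\le\alpha N$,
\begin{gather*}
\|Df_\theta(z)\|\le e^R,\qquad s_k(Df^T_\theta(z))\ge\eta,\\
\frac1N\log\|\ext^kDf^T_\theta(z)\|\ge TL(k/N)-2 .
\end{gather*}
For memoryless units, the last left side is also at most $TL(k/N)+2$.
\end{proposition}

\begin{proof}
We prove the bounds for all products
\[
M=(D_{T-1}+X_{T-1})\cdots(D_0+X_0),\qquad X_t=X(\theta_t,z_t),
\]
where the points $(\theta_t,z_t)$ are arbitrary and the $D_t$ are arbitrary real diagonal matrices of norm at most $R_0$. We call $(\theta_t,z_t,D_t)_{t<T}$ the parameters.

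\medskip\noindent
{\it Step 1: norms and truncation.} Write $A(\theta)=\sum a_k(U_k\cos k\theta+V_k\sin k\theta)$. The norms of $A(\theta)$ and $dA/d\theta$ are at most $\sum a_k(1+k)(\|U_k\|+\|V_k\|)$. This is a Lipschitz function of the Gaussian entries, with constant $O(1)$ and mean $O(\sqrt N)$. The same holds for $B$. By Gaussian concentration there are a constant $R\ge1$ and an event $\mathcal E$, of probability at least $1-e^{-cN}$, on which $R_0+\|X\|\le e^R$ everywhere and $X$ is $e^R$-Lipschitz from the supremum distance on $\T\times\T^N$ to the operator norm. We also take $e^R\ge3\gamma$.

Choose $\eta\in(0,1)$ with $(1-\alpha)\log\eta+RT<TL(1)-2$, and for $k\le N$ let
\[
\Phi_k(M)=\frac1N\sum_{i\le k}\log\max\{s_i(M),\eta\}.
\]
By the choice of $\eta$,
\begin{equation}\label{E:trunc}
\|M\|\le e^{RT},\ \ \Phi_N(M)\ge TL(1)-2\quad\Longrightarrow\quad s_k(M)\ge\eta\ \text{ for }k\le\alpha N .
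\end{equation}

\medskip\noindent
{\it Step 2: comparison of ensembles.} Fix the parameters. Let $(X'_t)$ be an independent copy of the family $(X_t)$, and put $\tilde X_t=(X_t+iX_t')/\sqrt2$. Define
\[
\tilde M=(D_{T-1}+\tilde X_{T-1})\cdots(D_0+\tilde X_0),\qquad \tilde M_0=\tilde X_{T-1}\cdots\tilde X_0 .
\]
Let $M_*$ be a product of $T$ independent real matrices with independent $\mathcal N(0,\gamma^2/N)$ entries. We claim that, uniformly in $k$ and in the parameters,
\begin{equation}\label{E:compare}
\E\Phi_k(M)=\E\Phi_k(\tilde M)+o(1),\qquad\E\Phi_k(\tilde M_0)=\E\Phi_k(M_*)+o(1),
\end{equation}
and that for each $\delta>0$ and large $N$,
\begin{equation}\label{E:conc}
\PP\big(\mathcal E\cap\{\max_k|\Phi_k(M)-\E\Phi_k(M)|>\delta\}\big)\le e^{-c(\delta)N^2}.
\end{equation}

Consider the moments $\mathsf m_q(M)=N^{-1}\operatorname{tr}(M^*M)^q$. Entries of $X_s$ and $X_t$ in different positions are independent, and
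\[
\E (X_s)_{ij}(X_t)_{ij}=\E(\tilde X_s)_{ij}\overline{(\tilde X_t)_{ij}}=\frac{\gamma^2}N\,\E[\zeta(\theta_s)\zeta(\theta_t)]\,\cos(z_{s,j}-z_{t,j}).
\]
Expand $\E \mathsf m_q$ by Wick's formula, as in \cite[Ch.~1]{MS}. Each pairing glues a polygon into a closed surface, and contributes $N^{\chi-2}$ times a bounded factor, where $\chi$ is the Euler characteristic. Up to $O(1/N)$ only spheres remain. These are the noncrossing pairings in which every pair consists of a matrix and an adjoint. Their contributions are equal for $M$ and $\tilde M$.

Now take $\tilde M_0$. In such a pairing, the letters lying between two paired letters include equally many matrices and adjoints. In the word $(\tilde M_0^*\tilde M_0)^q$, this forces $\tilde X_t$ to be paired with $\tilde X_t^*$ for the same $t$. The covariance of such a pair is $\gamma^2/N$. Hence $\E \mathsf m_q(\tilde M_0)=\E \mathsf m_q(M_*)+O(1/N)$.

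In each of the four ensembles, the Gaussian factors all have norm at most $e^R$ outside an exponentially unlikely set. Where this bound holds, $\mathsf m_q$ is an $O(1/N)$-Lipschitz function of the underlying standard Gaussian variables. Extend it with the same Lipschitz constant and apply Gaussian concentration. The probability that the norm bound holds and $\mathsf m_q$ deviates from its mean by a fixed amount is then at most $e^{-cN^2}$.

On a compact interval, finitely many moments determine a probability distribution to any given accuracy in the Wasserstein distance $W_1$. Each $\Phi_k$ is an $\eta^{-1}$-Lipschitz function, for $W_1$, of the distribution of the singular values, and it is bounded in $L^2(\PP)$. This proves \eqref{E:compare} and \eqref{E:conc}. It also shows that $\max_k|\Phi_k(M_*)-\E\Phi_k(M_*)|\to0$ in probability.

\medskip\noindent
{\it Step 3: the local dynamics can only help.} We have
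\[
N\Phi_k(M)=\max_{0\le j\le k}\big(\log\|\ext^jM\|+(k-j)\log\eta\big).
\]
So $u\mapsto\Phi_k\big((uD_{T-1}+\tilde X_{T-1})\cdots(uD_0+\tilde X_0)\big)$ is subharmonic on $\mathbb C$. For $|u|=1$ it has the same law as $\Phi_k(\tilde M)$, because $(\bar u\tilde X_t)_t$ has the same law as $(\tilde X_t)_t$. The mean value inequality gives $\E\Phi_k(\tilde M)\ge\E\Phi_k(\tilde M_0)$. By \eqref{E:compare},
\begin{equation}\label{E:herman}
\E\Phi_k(M)\ge\E\Phi_k(M_*)-o(1),
\end{equation}
with equality up to $o(1)$ if all $D_t$ vanish.

\medskip\noindent
{\it Step 4: independent matrices.} Each factor of $M_*$ multiplies the squared volume of a given $k$-frame by a product of independent variables $\gamma^2\chi^2_{N-i}/N$, $0\le i<k$. Taking logarithms, we get
\[
\E\Phi_k(M_*)\ge TL(k/N)-o(1)\qquad\text{for all }k\le N .
\]
Summing over the coordinate $k$-frames, we also get
\[
\E\|\ext^kM_*\|^2\le2^N\prod_{i<k}\big(\gamma^2(1-i/N)\big)^T .
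\]
By Markov's inequality, with probability tending to one, $N^{-1}\log\|\ext^kM_*\|\le TL(k/N)+1$ for all $k$. By \eqref{E:trunc}, again with probability tending to one, the left side equals $\Phi_k(M_*)$ for $k\le\alpha N$. Since $\Phi_k(M_*)$ is concentrated,
\[
\E\Phi_k(M_*)\le TL(k/N)+1+o(1)\qquad\text{for }k\le\alpha N .
\]

\medskip\noindent
{\it Step 5: all parameters at once.} On $\mathcal E$, the $\Phi_k(M)$ are Lipschitz functions of the parameters in the supremum distance, with a constant independent of $N$. It therefore suffices to control them on a net with $e^{O(N)}$ points, and \eqref{E:conc} allows a union bound over this net. By \eqref{E:herman} and Step 4, outside an event of probability $e^{-cN}$ we have $\Phi_k(M)\ge TL(k/N)-2$ for all parameters and all $k\le N$. In the same way, $\Phi_k(M)\le TL(k/N)+2$ when all $D_t$ vanish and $k\le\alpha N$. Now \eqref{E:trunc} removes the truncation.
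\end{proof}

\subsection{Proof of extensive chaos}

\begin{proof}[Proof of Theorem \ref{T:lyap}]
Let $R$ be as in Proposition \ref{P:finite}. Choose $K$ with
\[
R-K\delta/4<-\max|L|-1,
\]
and let $T$ be large. Apply Proposition \ref{P:finite} with $\alpha=1-\delta/4$. Apply Theorem \ref{T:crit} to each of the sets
\[
I_k=\{k,\dots,k+\lceil\sqrt N\rceil\},\qquad k\le k_1:=\lfloor(1-\delta/2)N\rfloor .
\]
All the conclusions hold together with probability at least $1-e^{-c_0N}$. Below, $o(1)$ refers to $N\to\infty$ with $T$ and $K$ fixed, and constants $C$ do not depend on $T$.

The first $\alpha N$ singular values of $Df^T$ lie in $[\eta,e^{RT}]$. Hence for $I=I_k$ the function $H$ is finite, and
\[
H(x)\ge\frac1N\sum_{i\le k}\lambda_i(T,x)-\frac CT-o(1)\ge L(k/N)-\frac{C+2}T-o(1).
\]
Also $\Delta=CT^{-b}+o(1)$, and $S^K(n,x)\le N^{-1}\sum_{i\le k}\max\{\lambda_i(n,x),-K\}+o(1)$. So for a.e.\ $\theta$, every $z$ and $k\le k_1$,
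\begin{equation}\label{E:truncsum}
\liminf_{n\to\infty}\frac1N\sum_{i\le k}\max\{\lambda_i(n,x),-K\}\ge L(k/N)-CT^{-b}-o(1).
\end{equation}
We take $T$, and then $N$, so large that the error terms add up to less than $\delta$.

If $\lambda_k(n,x)\le-K$ for some $k\le(1-\delta)N$, then the normalized sum in \eqref{E:truncsum}, taken up to $k_1$, is at most $R-K\delta/4$. By the choice of $K$ this cannot happen for large $n$. So the truncation is inactive for $k\le(1-\delta)N$, and (a) follows.

The second assertion of Theorem \ref{T:crit} gives, in the same way,
\[
\int\sum_{i\le k}\lambda_i(x)\,d\mu\ge\int\sum_{i\le k}\lambda_i(T,x)\,d\mu-\delta N .
\]
The opposite inequality holds without error term, by submultiplicativity of $\|\ext^k\cdot\|$. This proves (c). For memoryless units, submultiplicativity and Proposition \ref{P:finite} bound the upper limit in (b) by $L(k/N)+2/T$.
\end{proof}

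\begin{proof}[Proof of Corollary \ref{C:ext}]
For (a), use Theorem \ref{T:lyap}(a) with small $\delta$ and $k=\lfloor(1-\gamma^{-2})N\rfloor$. For large $n$ we get $\sum_i\lambda_i^+(n,x)\ge h_\gamma N/2$. Since $\lambda_1(n,x)\le R$, at least $h_\gamma N/(4R)$ of the exponents exceed $h_\gamma/4$.

For (b), write $\Sigma_k=\sum_{i\le k}\lambda_i$. Since the exponents decrease,
\[
(\Sigma_{k+j}-\Sigma_k)/j\le\lambda_k\le(\Sigma_k-\Sigma_{k-j})/j .
\]
Take $k=\lceil\alpha N\rceil$ and $j=\lceil\sqrt\delta N\rceil$, apply Theorem \ref{T:lyap}(a,b), and let $\delta\to0$. This gives the first limit. The second follows because $\ell$ is strictly decreasing.
\end{proof}

\section{Proof of the SRB property}

Here $N$ is fixed, and we use Proposition \ref{P:main} with $I=\emptyset$. The results (E1)--(E4) quoted below are stated in the Appendix.

\subsection{Empirical limits}

\begin{lemma}\label{L:emp}
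Let $I=\emptyset$, and let $w$ be a block weight as in Proposition \ref{P:main} such that $\log w$ is continuous with values in $(-\infty,\infty]$. Almost surely, every empirical limit $\mu$ of Lebesgue a.e.\ point satisfies
\[
\int\log w\,d\mu\le\log\int w\,d\Leb+C_\#Np^{1-b}+Y .
\]
\end{lemma}

\begin{proof}
Call the right side $\Gamma$. By Jensen's inequality it bounds the right side of \eqref{E:main}. For a.e.\ $\theta$, the set of $z$ with $W_m(\theta,z)>m^2Z_m(\theta)$ has measure at most $m^{-2}$. By Borel--Cantelli, for a.e.\ $x$,
\[
\limsup_{m\to\infty}\frac1m\sum_{i<m}\log w(F^{ip}x)\le\Gamma .
\]
Preimages of null sets are null, so for a.e.\ $x$ the same holds at $Fx,\dots,F^{p-1}x$. Average these $p$ inequalities. Every empirical limit is attained along multiples of $p$, and $\nu\mapsto\int\log w\,d\nu$ is lower semicontinuous.
\end{proof}

\begin{lemma}\label{L:inv}
Almost surely there is a finite number $\Gamma$ such that every empirical limit $\mu$ of Lebesgue a.e.\ point satisfies
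\[
\int\log\|(Df)^{-1}\|\,d\mu\le\Gamma .
\]
For $\gamma\ge1$, with probability at least $1-\delta$ one can take $\Gamma=C(N,\delta)-\log\gamma$.
\end{lemma}

\begin{proof}
Take $T=1$ and $w=\|(Df)^{-1}\|^{1/2}$, which is bounded away from zero. If $d_j$ is the distance from the $j$th column of a matrix $M$ to the span of the others, then $\|M^{-1}\|^2\le\sum_jd_j^{-2}$. For $M=Df_\theta(z)$, and given the other columns, $d_j$ is the absolute value of a Gaussian of variance $\gamma^2/N$. Hence
\[
\E\int w\,d\Leb\le CN^{5/4}\gamma^{-1/2}.
\]
Apply Lemma \ref{L:emp}, Markov's inequality and the tail bound for $Y$. The constant $C_\#$ is the same for all $\gamma\ge1$.
\end{proof}

\subsection{The entropy formula}

\begin{proof}[Proof of Theorem \ref{T:srb}]
Since $\|(Df)^{-1}\|^{-N}\le|\det DF|\le\|Df\|^N$, Lemma \ref{L:inv} gives the integrability of $\log|\det DF|$.

Let $\phi$ belong to a fixed countable dense subset of $C(\T\times\T^N)$. Write $\|\ext M\|=\max_{0\le k\le N}\|\ext^kM\|$, and consider the continuous block weights
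\[
w_T(x)=\|\ext Df^T(x)\|\,\exp\sum_{t<T}\phi(F^tx).
\]
We claim that
\begin{equation}\label{E:koz}
\limsup_{T\to\infty}\frac1T\log\int w_T\,d\Leb\le P_{\rm top}(\phi),
\end{equation}
where $P_{\rm top}$ is the topological pressure for $F$.

Given $\eta>0$, take $\varepsilon$ as in (E1), and so small that $\phi$ varies by at most $\eta$ on $\varepsilon$-balls. The norm $\|\ext^kM\|$ is at most the sum of the $k$-dimensional Jacobians of $M$ on the coordinate $k$-planes. By (E1) and Fubini's theorem, the integral of $\|\ext Df^T\|$ over any $(T,\varepsilon)$-Bowen ball is therefore at most $Ce^{\eta T}$. The Bowen balls centered at the points of a maximal $(T,\varepsilon)$-separated set cover the torus. Summing over them gives $\int w_T\,d\Leb\le Ce^{T(P_{\rm top}(\phi)+3\eta)}$ for large $T$. This proves \eqref{E:koz}.

Apply Lemma \ref{L:emp} to all the weights $w_T$. By Borel--Cantelli, the corresponding variables $Y_T$ are almost surely $o(T)$. By subadditivity, $\int\log\|\ext Df^T\|\,d\mu\ge T\int\sum_i\lambda_i^+d\mu$ for every invariant $\mu$. Divide by $T$ and let $T\to\infty$. Every empirical limit $\mu$ of a.e.\ point then satisfies
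\[
\int\sum_i\lambda_i^+d\mu\le P_{\rm top}(\phi)-\int\phi\,d\mu
\]
for all $\phi$ in our dense set. The right side is continuous in $\phi$, and by (E2) its infimum is $h_\mu(F)$. Together with (E3), this proves \eqref{E:pesin}.

For $\gamma>1$, Corollary \ref{C:ext}(a) gives at least $cN$ positive exponents $\mu$-a.e., so $\mu$ is an SRB measure by (E4). The bound on the entropy follows from \eqref{E:pesin} and Theorem \ref{T:lyap}(a), with $k=\lfloor(1-\gamma^{-2})N\rfloor$ and a smaller $\delta$.
\end{proof}

\subsection{A physical measure}

\begin{proof}[Proof of Theorem \ref{T:phys}]
Take $\gamma\ge1$ with $\log\gamma>C(N,\delta)$. With probability at least $1-\delta$, Lemma \ref{L:inv} and Theorem \ref{T:srb} provide an invariant measure $\mu$ that satisfies \eqref{E:pesin} and $\int\log\|(Df)^{-1}\|\,d\mu<0$. By (E3) and the ergodic decomposition of entropy, almost every ergodic component of $\mu$ satisfies \eqref{E:pesin}. So we can choose such a component $\nu$ with $\int\log\|(Df)^{-1}\|\,d\nu<0$. All $N$ exponents $\lambda_i$ of $\nu$ are positive, and $\log|\det DF|\in L^1(\nu)$. By (E4), $\nu$ is an SRB measure.

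Two orbits that are asymptotic in the past have the same $\theta$-coordinate. The unstable manifolds of $\nu$, which have dimension $N$, are therefore open subsets of the fibers $\{\theta\}\times\T^N$. A Lebesgue null set meets almost every fiber in a null set, and $\nu$ projects to Lebesgue measure in $\theta$. So $\nu$ gives such a set measure zero. Thus $\nu$ is absolutely continuous and ergodic, and it is physical by Birkhoff's theorem.
\end{proof}

\section*{Appendix}

\noindent{\bf Results quoted from smooth ergodic theory}

\medskip
Let $F$ be a $C^\infty$ map of a torus, not necessarily invertible, and let $\mu$ be an invariant probability measure. The $(T,\varepsilon)$-Bowen ball around $x$ is the set of $y$ with $d(F^tx,F^ty)\le\varepsilon$ for $0\le t<T$.

\begin{itemize}
\item[(E1)] (Yomdin \cite{Yom}.) For every $\eta>0$ and every sufficiently small $\varepsilon>0$ there is $C$ with the following property. Let $V$ be a translate of a coordinate subtorus, and let $\mathcal B$ be a $(T,\varepsilon)$-Bowen ball. Then the integral over $V\cap\mathcal B$ of the Jacobian of $F^T|_V$ is at most $Ce^{\eta T}$.
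\item[(E2)] (Newhouse \cite{New89}; see also \cite{Buzzi}.) The map $\mu\mapsto h_\mu(F)$ is upper semicontinuous. Consequently \cite[Theorem 9.12]{Wal},
\[
h_\mu(F)=\inf_{\phi\text{ continuous}}\Big(P_{\rm top}(\phi)-\int\phi\,d\mu\Big).
\]
\item[(E3)] (Ruelle \cite{Rue}.) $h_\mu(F)\le\int\sum_i\lambda_i^+\,d\mu$.
\item[(E4)] (Qian and Zhu \cite{QZ}, extending \cite{LY}.) If $\log|\det DF|\in L^1(\mu)$ and equality holds in (E3), then the conditional measures of the natural extension of $\mu$ on unstable sets project to absolutely continuous measures on unstable manifolds. Critical points and zero exponents are allowed.
\end{itemize}

\end{document}
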